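\documentclass[11pt]{article}
\usepackage[a4paper,hmargin=2.75cm,vmargin=3cm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thm}{Theorem}
\numberwithin{equation}{section}
\setlist[enumerate]{label={(\roman*)}}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\mc}{\mathsf c}
\newcommand{\md}{\mathsf d}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\pair}[1]{\langle\Pi,#1\rangle}
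\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\ai}{Ai}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pv}{p.v.}

\title{\bf The inverse Dirichlet problem for Stark and anharmonic operators
with square integrable perturbations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $V$ be a potential of power growth in the half-line, for instance $x^\alpha$ with any
$\alpha>0$, or any polynomial that tends to $+\infty$. Let $\mu_n$ and $u_n$ be its Dirichlet
eigenvalues and norming constants. Given real numbers $\la_1<\la_2<\cdots$ and $w_n>0$, put
$D_{kn}=(\la_k-\la_n)/(\mu_k-\mu_n)$ for $k\ne n$ and $D_{nn}=w_n/u_n$. We prove that these
numbers are the spectral data of $V+c+q$, for some constant $c$ and some real
$q\in L^2(\R_+)$, if and only if
$\sum_{k,n}u_{\max(k,n)}(D_{kn}-1-\log D_{kn})<\infty$. This determines all the spectra
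and all the isospectral sets. For the Stark potential $V(x)=x$, the sum equals
$\frac14\int_0^\infty q^2$.
\end{abstract}

\noindent{\small\textbf{2010 MSC:} 34A55, 34B20, 34L15, 34L40, 81Q10}

\section{Introduction}

The object of this paper is to characterize the spectral data of the operators
\[
H_q:=-\frac{d^2}{dx^2}+V(x)+q(x),\qquad x\in\R_+:=[0,\infty),
\]
with a Dirichlet condition at the origin, when $q$ runs over the whole real space
$L^2:=L^2_\R(\R_+)$. The potential $V\in L^2_{\rm loc}(\R_+)$ is real and fixed. For large $x$
it is assumed to be smooth and positive, with
\begin{equation}\label{eq:V}
xV'(x)\ge c_0V(x),\qquad |V^{(l)}(x)|\le C_l\,x^{-l}V(x)\quad(l\ge1),
\end{equation}
where $c_0>0$. This covers the Stark potential $x$, every power $x^\alpha$ with $\alpha>0$,
and every polynomial that tends to $+\infty$.

The spectrum of $H_q$ consists of simple eigenvalues $\la_1(q)<\la_2(q)<\cdots$. The norming
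constants are $w_n(q):=\varphi_n'(0)^2$, where $\varphi_n$ are the normalized eigenfunctions.
We put $\mu_n:=\la_n(0)$ and $u_n:=w_n(0)$. By \emph{data} we mean any strictly increasing
real sequence $\{\la_n\}$ together with any positive sequence $\{w_n\}$. Their \emph{entropy} is
\[
\cE:=\sum_{k,n=1}^\infty u_{\max(k,n)}\Phi(D_{kn}),\qquad \Phi(t):=t-1-\log t\ge0,
\]
where
\[
D_{kn}:=\frac{\la_k-\la_n}{\mu_k-\mu_n}\quad(k\ne n),\qquad D_{nn}:=\frac{w_n}{u_n}.
\]
Our results are Theorems~\ref{thm:main} and~\ref{thm:stark}, which together say the following.

\begin{thm}
Assume \eqref{eq:V}. Given data $\{\la_n,w_n\}$, there exist $c\in\R$ and $q\in L^2$ with
\[
\la_n=\la_n(q)+c,\qquad w_n=w_n(q)\qquad(n\ge1)
\]
if and only if $\cE<\infty$. The pair $(c,q)$ is unique. If $V(x)=x$, and $a_n$ are the zeros
of the Airy function, then every $q\in L^2$ satisfies
\begin{equation}\label{eq:sumrule}
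\int_0^\infty q(x)^2dx=4\sum_{n}\Phi\bigl(w_n(q)\bigr)
+8\sum_{k<n}\Phi\Bigl(\frac{\la_n(q)-\la_k(q)}{a_k-a_n}\Bigr).
\end{equation}
\end{thm}

In particular, eigenvalues and norming constants can be prescribed independently, and every
isospectral set is described by the single condition $\sum u_n\Phi(w_n/u_n)<\infty$
(Corollary~\ref{cor:iso}). For the Stark operator this condition reads $\{\log w_n\}\in\ell^2$.

If $V=x^\alpha$, then $u_n\asymp n^{2(\alpha-1)/(\alpha+2)}$. For $\alpha\ge1$ the weights are
bounded below, so $\Phi(t)$ may be replaced by $(t-1)^2$ in the condition $\cE<\infty$. For
$\alpha<1$ the perturbed data need not be asymptotic to the unperturbed ones. For example, the
theorem allows $w_n=u_n\exp(-1/(j^2u_n))$ along $n=2^j$. Hence the result cannot be obtained by
linearizing the spectral data at high energy.

The model for theorems of this kind is the work of P\"oschel and Trubowitz \cite{PT} on $L^2$
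potentials in a bounded interval. Among confining potentials, the harmonic oscillator is the best
understood. McKean and Trubowitz \cite{MT} studied its isospectral class. Chelkak, Kargaev and
Korotyaev \cite{CKK} characterized its spectral data on the line for perturbations with
$q',xq\in L^2$. Chelkak and Korotyaev \cite{CK} did the same in the half-line, and pointed out
that the case $q\in L^2$ was open. These two characterizations are the results closest to ours.
They depend on generating functions that are specific to the Hermite basis.

For the Stark operator in the half-line, Latifova and Khanmamedov \cite{LK} gave a reconstruction
procedure for rapidly decaying $q$. Toloza and Uribe \cite{TU,TU2} found sharp asymptotics of the
spectral data when $q,q'\in L^2((1+x)^rdx)$, $r>1$, as a step towards the isospectral problem.
Their paper \cite{TU} is the starting point of this one. We solve that problem in $L^2$; we do not
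single out the data of their smaller weighted spaces. We know of no earlier characterization for
a general potential of power growth.

The form of the answer is inspired by the theorems of Killip and Simon \cite{KS1,KS2} on $L^2$
perturbations of free operators. Identity \eqref{eq:sumrule} is what one would guess by applying
the large deviation method of Gamboa, Nagel and Rouault \cite{GNR} to the tridiagonal models of
\cite{DE} and to their edge limit, the stochastic Airy operator \cite{RRV}, at low temperature
(see \cite{CLS} for that regime). Our proof uses no probability.

The main step is to compare both $\norm q_2^2$ and $\cE$ with a weighted $H^{1/2}$ norm of a phase
shift, one dyadic range of energies at a time. The first comparison is an analog of the strong
Szeg\H o theorem \cite{Si,Ry}, and uses the relative Pr\"ufer variables of \cite{KRS}. The second
uses averaging over boundary conditions, as in the theory of Clark measures \cite{Cl}. Potentials
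are then constructed by the Darboux transformations of \cite{PT,GST}.

Section~\ref{sec:prelim} contains notation and two tools, and Section~\ref{sec:solutions} the
estimates on solutions. The two comparisons occupy Sections~\ref{sec:phase} and~\ref{sec:data}.
The inverse problem is solved in Section~\ref{sec:inverse}, and \eqref{eq:sumrule} is proved in
Section~\ref{sec:stark}. The Appendix treats the unperturbed equation and a bound on spectral
projections.

\section{Preliminaries}\label{sec:prelim}

A prime denotes $\partial_x$, a dot denotes the derivative in the spectral parameter, and
$\{f,g\}:=fg'-f'g$. After a change of $V$ on a bounded interval we may arrange that
\begin{equation}\label{eq:normal}
V\text{ is smooth and nondecreasing on }\R,\qquad V=0\text{ on }(-\infty,0].
\end{equation}
\emph{We assume this until the end of the proof of Theorem~\ref{thm:main}}, where it is removed.
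We also assume $\norm q_2\le M$. Implicit constants may depend on $V$ and $M$.

For large $\la$, define $X(\la)$ by $V(X(\la))=\la$. By \eqref{eq:V},
\begin{equation}\label{eq:X}
s^{c}\le X(s\la)/X(\la)\le s^{C}\quad(s\ge1),\qquad |\partial_\la^lX(\la)|\lesssim\la^{-l}X(\la),
\end{equation}
with $c,C>0$. For large integers $j$ we use the scales
\[
\La=\La_j:=2^j,\qquad X=X_j:=X(\La),\qquad v=v_j:=\La/X,\qquad N=N_j:=\La^{1/2}X .
\]
The letter $K$ stands for a fixed constant, as large as needed. A quantity is \emph{negligible} if
it is $O(\La^{-L})$ for every $L$.

Let $\psi(x,z)$ be the solution of $-\psi''+(V+q)\psi=z\psi$ that is square integrable at
$+\infty$, and let $m:=\psi'/\psi$. We write $\cE(q)$ for the entropy of the data of $H_q$, and
\[
\delta_n:=\la_n-\mu_n,\qquad \cL:=\sum_n\mu_n^{-1/2}\delta_n^2 .
\]
We use the following standard facts. The data determine the potential (the Borg--Marchenko
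theorem, see \cite{GS}). Each $\la_n(q)$ and $w_n(q)$ is continuous under weak convergence in
$L^2$. The bound $|\int q\varphi^2|\le M\norm{\varphi'}_2^{1/2}\norm\varphi_2^{3/2}$ and the min-max
principle give
\begin{equation}\label{eq:minmax}
|\delta_n|\lesssim\mu_n^{1/4}.
\end{equation}
Finally, if $\la_{n,x}$ and $w_{n,x}$ are the Dirichlet data on $(x,\infty)$, then $m(x,\cdot)$ is
a Herglotz function and
\begin{equation}\label{eq:dubrovin}
\dot m(x,z)=\sum_n\frac{w_{n,x}}{(\la_{n,x}-z)^2},\qquad \partial_x\la_{n,x}=w_{n,x}.
\end{equation}

A \emph{test function} is a smooth real $\phi$ supported in $|\la|\lesssim\La$, with
$\partial^l\phi=O(\La^{-l})$ for all $l$. For $z\in\C_+$ with $|z|\le K\La$, put
$\eta:=\im z/\La$. We write $F\prec A$ if $|F(z)|\lesssim\eta^{-C}A$ on this set for some $C$. We
also put
\[
\langle F\rangle:=\La^{-2}\iint_{z\in\C_+,\,|z|\le K\La}\eta^{L}|F(z)|\,d^2z,
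\]
with $L$ fixed and as large as needed, so that $F\prec A$ implies $\langle F\rangle\lesssim A$.
The Hilbert transform is $\cH\zeta(t):=\pi^{-1}\pv\int\zeta(s)(t-s)^{-1}ds$.

\begin{lemma}\label{lem:smooth}
Let $F$ be analytic in $\C_+$, with at most power growth towards $\R$, and let $\phi$ be a test
function. Then the distributional boundary values of $F$ satisfy
\[
\Bigl|\int\phi F\,d\la\Bigr|\lesssim\La\langle F\rangle,\qquad
\bigl|\partial^l[\cH(\phi\im F)+\phi\re F]\bigr|\lesssim\La^{-l}\langle F\rangle\quad(l\ge0).
\]
\end{lemma}
\begin{proof}
Take an almost analytic extension $\tilde\phi$, supported in $|z|\le K\La$, with
$|\bar\partial\tilde\phi|\lesssim\eta^{L'}/\La$ for every $L'$. Stokes' formula gives
$\int\phi F=2i\iint_{\C_+}F\,\bar\partial\tilde\phi$, which is the first bound. For the second,
apply this formula to $F(z)/(z-t+i0)$ and take imaginary parts.
\end{proof}

We use the seminorm
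\[
\norm\zeta_{1/2}^2:=\int\zeta\,\cH\dot\zeta\,d\la
=\frac1{2\pi}\iint\frac{(\zeta(s)-\zeta(t))^2}{(s-t)^2}\,ds\,dt .
\]
If $\zeta$ is supported in $|\la|\lesssim\La$, then
$\La^{-1/2}\norm\zeta_2+\norm{\phi\zeta}_{1/2}\lesssim\norm\zeta_{1/2}$ for every test function
$\phi$.

A \emph{symbol} is a real function $a(x,\omega)$ on $\R_+\times\R$, even in $\omega$ and supported
in $|\omega|\lesssim\La^{1/2}$, with $|\partial_\omega^la|+|\partial_\omega^la'|\lesssim\La^{-l/2}$
for all $l$. Put
\[
\check a(x,t):=\frac1{2\pi}\int a(x,\omega)\cos\omega t\,d\omega,\qquad
Q[a](q):=\int_0^\infty\!\!\int_0^\infty q(x)q(x+t)\check a(x,t)\,dt\,dx .
\]
Integration by parts gives, for every $L$,
\begin{equation}\label{eq:kernel}
|\check a|+|\check a'|\lesssim\La^{1/2}(1+\La^{1/2}|t|)^{-L}.
\end{equation}

\begin{lemma}\label{lem:garding}
If $b$ is a symbol, then $Q[b^2](q)\ge-C\La^{-1/2}$.
\end{lemma}
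\begin{proof}
For $t\ge0$, \eqref{eq:kernel} shows that $\int\check b(x,x-s)\check b(x+t,x+t-s)\,ds$ differs
from $(b^2)\check{\ }(x,t)$ by $O((1+\La^{1/2}t)^{-2})$. By Schur's test, $2Q[b^2](q)$ differs by
$O(\La^{-1/2})$ from $\int_\R|\int q(x)\check b(x,x-s)dx|^2ds$.
\end{proof}

\section{Estimates on solutions}\label{sec:solutions}

\subsection{The Weyl functions}

Let $m_0$ be the function $m$ for $q=0$. Let $E$ be the solution of $-E''+VE=zE$ that is
proportional to $e^{-i\sqrt z\,x}$ for $x\le0$. Define
\[
m_-:=-\frac{E'}E,\quad G:=\frac{-1}{m+m_-},\quad G_0:=\frac{-1}{m_0+m_-},\quad
\Delta:=m-m_0,\quad p:=\sqrt{z-V(x)},
\]
with $\im p>0$. Thus $G(x,z)$ is the Green function at $(x,x)$ of the operator on the line with
potential $V+q\mathbf 1_{(x,\infty)}$. We have
\begin{equation}\label{eq:riccati}
G-G_0=GG_0\Delta,\qquad \Delta'+(m+m_0)\Delta=q .
\end{equation}

\begin{lemma}\label{lem:weyl}
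The following bounds hold for $0\le x\le X(K\La)$, the norms being taken over this interval.
\begin{enumerate}
\item Each of $m,m_0,m_-$ differs from $ip$ by a function $\prec1$. Each of $G,G_0$ differs from
$i/(2p)$ by a function $\prec\La^{-1}$.
\item $\Delta\prec\La^{-1/4}$, $\norm\Delta_2\prec\La^{-1/2}$, and
$\norm{\Delta+\int_0^\infty q(\cdot+t)e^{2ipt}dt}_2\prec\La^{-1}$. If $\eta\ge\La^{-1/5}$, then
\begin{equation}\label{eq:Delta}
|\Delta(x,z)|\le\int_0^\infty|q(x+t)|e^{-c\eta\sqrt\La\,t}dt .
\end{equation}
\item $m_0(0,z)-i\sqrt z\prec\La^{-L}$ for every $L$.
\end{enumerate}
\end{lemma}
\begin{proof}
First let $\eta\ge\La^{-1/5}$. For all $x$ we have $\im p\gtrsim\eta\La^{1/2}$ and
$|p'|/\im p\lesssim1/\eta$. The Riccati equation for $h=m-ip$ takes the form
\begin{equation}\label{eq:fixed}
h(x)=-\int_x^\infty e^{2i\int_x^tp}\bigl(q-ip'-h^2\bigr)(t)\,dt .
\end{equation}
Since $\eta^2\La^{1/2}$ is large, the right side is a contraction on a ball of radius $C/\eta$ in
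$L^\infty(\R_+)$. Its fixed point gives a decaying solution, so it equals $m-ip$. The same argument
applies to $m_0$ and, integrating from the left, to $m_-$. This proves (i). By \eqref{eq:riccati},
\[
\Delta(x)=-\int_0^\infty q(x+t)\exp\Bigl(\int_x^{x+t}(m+m_0)\Bigr)dt .
\]
The exponent has real part at most $-c\eta\La^{1/2}t$. For $t\le1$ it equals
$2ip(x)t+O((t+\La^{1/2}t^2)/\eta)$. This gives \eqref{eq:Delta}, and the rest of (ii) follows by
Young's inequality. Likewise $|m_0(0,z)-i\sqrt z|\le\int_0^\infty V(t)e^{-c\eta\sqrt\La t}dt$,
which gives (iii) because $V$ vanishes to infinite order at $0$.

Now let $\eta<\La^{-1/5}$. A Herglotz function satisfies $|F(z)|\lesssim|F(i\La)|/\eta$, so every
quantity in the statement is $O(\La^C/\eta)$. Any power of $\La$ is bounded by a power of
$1/\eta$, and the assertions follow.
\end{proof}

\subsection{The Pr\"ufer angles}

For $\la>0$, normalize $E$ so that $|E|=\la^{-1/4}$ for $x\le0$ and $\psi_0:=\im E$ is positive
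and square integrable near $+\infty$. Write $E=\sqrt y\,e^{i\theta_0}$, with
$\theta_0\in(0,\pi)$ for large $x$. Then $\theta_0'=-1/y$ and $m_-=-y'/(2y)+i/y$. Define the
continuous function $\theta(x,\la)$ by
\[
m=\frac{y'}{2y}-\frac{\cot\theta}y,\qquad\theta\in(0,\pi)\text{ for large }x .
\]
The \emph{phase shift} is $\xi:=\theta-\theta_0$. We also put $\tau:=y\dot\theta_0$. Direct
computation gives
\begin{equation}\label{eq:prufer}
\begin{gathered}
G=ye^{i\theta}\sin\theta,\qquad \xi'=q\im G,\qquad \dot y+\tau y'=\tau'y,\\
\sin2\theta=2\im(Gm_-)+y'\sin^2\theta .
\end{gathered}
\end{equation}
The third identity expresses the equality of the mixed derivatives of $\theta_0$. The next lemma
concerns only $V$, and is proved in the Appendix.

\begin{lemma}\label{lem:frame}
Let $\La/K\le\la\le K\La$ and $0\le x\le X(K\La)$.
\begin{enumerate}
\item $|m_-|\lesssim\La^{1/2}$ and $\log(2+y)\lesssim\log\La+(V-\la)_+^{3/2}/v$. If $V(x)<\la$, then
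$y\le2\sqrt\la/(\la-V)$.
\item If $\la\le2\La$ and $x=X(4\La)$, then $|G_0|\lesssim\La^{-1/2}$ and $\im G_0$ is negligible.
\item For every $L$ there is a function $\tilde\tau\asymp1/v$ with
\[
|\tau-\tilde\tau|+|\tau'-\tilde\tau'|\lesssim\La^{-L},\qquad
|\partial_\la^l\tilde\tau|+|\partial_\la^l\tilde\tau'|\lesssim\La^{-l}/v\quad(l\ge0).
\]
Moreover, $|\partial_\la^l\tau(0,\la)|\lesssim\La^{-l}/v$.
\end{enumerate}
\end{lemma}

In the rest of this section $x=0$. Then $m=-\sqrt\la\cot\theta$. By oscillation theory
$\theta(\la_n)=\pi n$, and $w_n=\sqrt{\la_n}/\dot\theta(\la_n)$. From
$\dot m=\norm\psi_2^2/\psi(0)^2$ we obtain
\begin{equation}\label{eq:thetadot}
\dot\theta=\frac{\sqrt\la\,\norm\psi_2^2}{\psi'(0)^2+\la\psi(0)^2}+O(1/\la)\gtrsim\la^{-1/2},
\end{equation}
where the lower bound comes from the contribution of $(0,1)$ to the norm. Hence, for large real
$a$ and $b$, we may define
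\[
\theta(\la(a))=\pi a=\theta_0(\mu(a)),\qquad\delta(a):=\la(a)-\mu(a),\qquad
D(a,b):=\frac{\la(a)-\la(b)}{\mu(a)-\mu(b)} .
\]
Since $\dot\theta_0=\sqrt\la\,\tau\asymp X(\la)/\sqrt\la$, Lemma~\ref{lem:frame} gives, when
$\mu(a),\mu(b)\asymp\La$,
\begin{equation}\label{eq:index}
a\asymp N,\quad\partial_a\mu\asymp\La/N,\quad|\partial_a^l\mu|\lesssim\La N^{-l},\quad
|\delta(a)|\lesssim\La^{1/2},\quad D(a,b)\lesssim X .
\end{equation}
The fourth bound uses \eqref{eq:minmax} and monotonicity, and the fifth uses \eqref{eq:thetadot}.
On the diagonal, $D(n,n)=D_{nn}(\mu_n/\la_n)^{1/2}$. Finally $u_n=1/\tau(0,\mu_n)$, so that
\begin{equation}\label{eq:u}
u_n\asymp v\ \text{ if }\mu_n\asymp\La,\qquad nu_n\asymp\mu_n^{3/2},\qquad
\sum_{n\ge k}u_n\mu_n^{-2}\lesssim\mu_k^{-1/2}.
\end{equation}

\section{The phase shift}\label{sec:phase}

Choose $g_0\in C_c^\infty(1/2,2)$ so that the functions $g=g_j:=g_0(\cdot/\La_j)$ satisfy
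$\sum_jg_j^2=1$ on $(0,\infty)$. Put $x_1:=X(4\La)$, $\zeta:=g\,\xi(x,\cdot)$, and
\[
A_j(x):=v\norm\zeta_{1/2}^2,\qquad B_j(x):=v\La^{-1}\norm\zeta_2^2\lesssim A_j(x).
\]
We regard functions of $(x,\la)$ as symbols through the substitution $\la=V(x)+\omega^2/4$. In
this sense $a_j:=vg_j^2\tilde\tau$ and $g_j^2$ are symbols.

\begin{lemma}\label{lem:energy}
For $0\le x\le x_1$ and $\La^{-1/3}\le\eps\le1/4$,
\begin{multline*}
\Bigl|A_j(x)-\frac\pi2Q[a_j](q\mathbf 1_{(x,\infty)})\Bigr|
\lesssim X^{-1/2}\int_x^{x_1}|q|\bigl(\eps^{-1}B_j^{1/2}+\eps^{1/4}A_j^{1/2}\bigr)\\
+\La^{-2/3}\sup_{[x,x_1]}A_j^{1/2}+\La^{-1/2}.
\end{multline*}
\end{lemma}
\begin{proof}
\emph{The endpoint.} For $x\ge X(3\La)$, the contraction argument for \eqref{eq:fixed} works in
the whole disk $|z|\le\frac52\La$. So $\psi$ has no zeros there, and $\Delta,\dot\Delta=O(1)$ on
the support of $g$. At $x_1$ we have $\xi=\arg(G/G_0)=-\arg(1-G_0\Delta)$, which is negligible by
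Lemma~\ref{lem:frame}(ii). Also $\dot\xi=O(\La^C)$, because
$\dot G_0=(\tau'+2\tau\re m_-)G_0+\tau e^{2i\theta_0}$. Hence
$A_j(x_1)\le v\norm\zeta_2\norm{\dot\zeta}_2$ is negligible.

\emph{The derivative.} By Lemmas~\ref{lem:smooth} and~\ref{lem:weyl}, $-\cH(g\im G)=g\re G+r$ with
$\dot r=O(\La^{-3/2})$. Then \eqref{eq:prufer} gives
\[
A_j'=2vq\int(g\re G+r)\dot\zeta\,d\la=vq\,(T_1+T_2),
\]
where
\[
T_1:=2\int g^2\re G\;\dot\xi\,d\la,\qquad T_2:=2\int(\dot g\re G-\dot r)\zeta\,d\la .
\]

\emph{The term $T_1$.} Write $2\re G\,\dot\xi=y\,\partial_\la\sin^2\theta-\tau\sin2\theta$.
Integration by parts and \eqref{eq:prufer} yield
\[
T_1=-\im\int\bigl[2g^2\tau m_-+g^2\tau'+2g\dot g\bigr]G\,d\la .
\]
This vanishes if $q=0$, so $G$ may be replaced by $G-G_0=GG_0\Delta$. We may also replace $\tau$
by $\tilde\tau$, at the cost of an arbitrarily high power of $1/\La$. Indeed,
$|\im(Gm_-)|\le1+|m_-|\im G$ and $\int g^2\im G\lesssim\La^{1/2}$. Now we use
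Lemma~\ref{lem:smooth}. By Lemma~\ref{lem:weyl}, $GG_0\prec\La^{-1}$ and
$m_-GG_0-1/(4ip)\prec\La^{-1}$. Therefore, up to an error $O(\La^{-1/2})$ in $L^2(0,x_1)$,
\[
vT_1(x)=\im\int\frac{vg^2\tilde\tau}{2ip}\int_0^\infty q(x+t)e^{2ipt}dt\,d\la
=-\frac\pi2\int_0^\infty q(x+t)\check a_j(x,t)\,dt .
\]
In the last step the range $\la<V(x)$ contributes nothing, and $\omega=2p$ in the remaining range.

\emph{The term $T_2$.} Since $\dot g\re G=-\cH(\dot g\im G)+O(\La^{-3/2})$,
\[
|T_2|\lesssim\La^{-1}\norm\zeta_2+\La^{-1}\int_{\La/2}^{2\La}\im G\,|\cH\zeta|\,d\la .
\]
Where $\la\ge V(x)+\eps\La$ we have $\im G\le y\lesssim\eps^{-1}\La^{-1/2}$. This range and the
first term contribute $O(\eps^{-1}X^{-1/2}B_j^{1/2})$ to $vT_2$.

Let $h$ be the restriction of $\im G$ to the rest of $[\La/2,2\La]$. We may suppose
$V(x)\ge\La/4$, since otherwise $h=0$. Then $V(t)\ge V(x)-Cv|x-t|$ for all $t$. Put
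$P(\la):=\int_{-\infty}^\la\im G$. Lemma~\ref{lem:density} gives
\begin{align}
P(V(x)+\nu)&\lesssim\nu^{1/2}&&(\nu\ge\La^{2/3}),\label{eq:P1}\\
P(V(x)-\nu)&\lesssim\nu^{-1}\int e^{-\sqrt\nu|x-t|}q(t)^2dt+v^2\nu^{-5/2}&&(\nu>0).\label{eq:P2}
\end{align}
In particular $\int h\lesssim(\eps\La)^{1/2}$. We claim that
\begin{equation}\label{eq:LlogL}
\int h\log(2+\La^{1/2}h)\,d\la\lesssim\La^{1/2}+b(x)^2/v,\qquad\text{where}\quad
\norm b_2^2\lesssim\log\La .
\end{equation}
To see this, use $h\le y$ and Lemma~\ref{lem:frame}(i), and decompose dyadically in
$\nu=|\la-V(x)|$. By \eqref{eq:P1}, the range $\la\ge V(x)+\La^{2/3}$ contributes
$O(\sum\nu^{1/2}\log(C\La/\nu))=O(\La^{1/2})$. In the remaining range, the term $\log\La$
contributes $O(\La^{1/3}\log\La)$. The term $(V-\la)_+^{3/2}/v$ matters only for
$v^{2/3}\le\nu\lesssim\La$. By \eqref{eq:P2} it contributes $O(b^2/v+v^{1/3})$, where
$b^2:=\sum_\nu\nu^{1/2}e^{-\sqrt\nu|\cdot|}*q^2$. This sum has $O(\log\La)$ terms, which proves
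\eqref{eq:LlogL}.

The inequality $st\le s\log(1+s)+e^t$ shows that $\int h(s)\log(4\La/|s-t|)\,ds$ also obeys the
bound \eqref{eq:LlogL}, uniformly for $t\in[\La/2,2\La]$. On that interval the kernel of
$(\La^{-2}-\partial_\la^2)^{-1/2}$ is $O(\log(4\La/|s-t|))$. By the duality of $H^{1/2}$ and
$H^{-1/2}$,
\[
\frac v\La\int h|\cH\zeta|
\lesssim\frac v\La\norm\zeta_{1/2}\,(\eps\La)^{1/4}\bigl(\La^{1/2}+b^2/v\bigr)^{1/2}
\lesssim\bigl(\eps^{1/4}X^{-1/2}+\La^{-3/4}b\bigr)A_j^{1/2}.
\]
Integrating $A_j'$ over $[x,x_1]$ completes the proof.
\end{proof}

Put
\[
s_j:=X^{-1/6}\norm q_{L^{3/2}(0,X(K\La))},\qquad R_j:=X^{-1/2}\int_0^{x_1}|q|A_j^{1/2}.
\]
By H\"older's inequality, every interval $I\subset[0,X(K\La)]$ satisfies
\begin{equation}\label{eq:holder}
X^{-1/2}\int_I|q|\le(|I|/X)^{1/3}s_j .
\end{equation}

\begin{proposition}\label{prop:upper}
$\sum_j\bigl(s_j^2+R_j+A_j(0)\bigr)\lesssim1$.
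\end{proposition}
\begin{proof}
By \eqref{eq:kernel}, $|Q[a_j](q\mathbf 1_{(x,\infty)})|\lesssim\norm q_{L^2(x,x_1)}^2+\La^{-1}$.
Take $\eps=1/4$ in Lemma~\ref{lem:energy}, and take the supremum over $[x,x_1]$. This gives
$A_j(x)\lesssim\norm q^2_{L^2(x,x_1)}+\La^{-1/2}$. Let $q_l$ be the $L^2$ norm of $q$ on
$(X_{l-1},X_l)$, the first of these intervals being extended to $0$. Then
\[
s_j\lesssim\sum_{l\le j+C}(X_l/X_j)^{1/6}q_l,\qquad
R_j\lesssim\La_j^{-1/4}+\sum_{l\le l'\le j+2}(X_l/X_j)^{1/2}q_lq_{l'} .
\]
By \eqref{eq:X} and Schur's test, $\sum(s_j^2+R_j)\lesssim1$.

Since $v\tilde\tau\asymp1$, both $a_j-cg_j^2$ and $Cg_j^2-a_j$ are squares of symbols for suitable
$c,C>0$. By Lemma~\ref{lem:garding},
\begin{equation}\label{eq:compare}
|Q[a_j](q)|\lesssim Q[g_j^2](q)+C\La^{-1/2},\qquad
|Q[g_j^2](q)|\lesssim|Q[a_j](q)|+\La^{-1/2}.
\end{equation}
Let $\chi_J:=1-\sum_{j\ge J}g_j^2$. The kernels $\check\chi_J$ form an approximate identity as
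$J\to\infty$, so
\begin{equation}\label{eq:telescope}
\sum_{j\ge J}Q[g_j^2](q)=\tfrac12\norm q_2^2-Q[\chi_J](q).
\end{equation}
Hence $\sum|Q[a_j](q)|\lesssim1$. Lemma~\ref{lem:energy} now gives $\sum A_j(0)\lesssim1$.
\end{proof}

For the converse we consider a bounded sequence of potentials $q$. We call an array $c_j(q)\ge0$
\emph{evanescent} if
\[
\lim_{J\to\infty}\ \limsup_q\ \sum_{j\ge J}c_j(q)=0,
\]
the upper limit being taken along the sequence.

\begin{proposition}\label{prop:lower}
Suppose that $q\to0$ weakly, that $\cL(q)\to0$, and that $A_j(0)$ is evanescent. Then
$\norm q_2\to0$.
\end{proposition}
\begin{proof}
For $\phi\in C_c^\infty(-1,5)$ put $I\phi(s):=\frac12\int_s^\infty\phi(t)(t-s)^{-1/2}dt$. By Abel
inversion, every $\Psi\in C_c^\infty(-1,5)$ agrees on $\R_+$ with some $I\phi$. Let
$F(s):=-\int_s^\infty\phi$ and $x_2:=X(6\La)$. The problem on $(x_2,\infty)$ has no eigenvalue
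below $5\La$. Hence \eqref{eq:dubrovin} gives
\[
\sum_n\bigl[F(\la_n/\La)-F(\mu_n/\La)\bigr]
=-\frac1{\pi\La}\im\int\phi(\la/\La)\int_0^{x_2}\Delta\,dx\,d\la .
\]
Write $2ip\Delta=q-\Delta'-(m+m_0-2ip)\Delta$, divide by $2ip$, and integrate by parts in $x$.
Lemma~\ref{lem:weyl} shows that $\int_0^{x_2}(\Delta-q/(2ip))\,dx\prec\La^{-3/4}+X^{1/2}\La^{-1}$.
Lemma~\ref{lem:smooth} then yields
\[
X^{-1/2}\Bigl|\int q\,\Psi(V/\La)\,dx\Bigr|
\lesssim(X\La)^{-1/2}\sum_{\mu_n\le6\La}|\delta_n|+\La^{-1/4}.
\]
If $\cL_l$ is the part of $\cL$ with $\mu_n\asymp\La_l$, then the sum of $|\delta_n|$ over that
range is $O((X_l\La_l\cL_l)^{1/2})$. By Schur's test, the square of the left side is evanescent.

Let $\gamma_j:=X^{-1/2}\sup_{x\le x_1}|\int_0^xq|$ and $\eps>0$. By \eqref{eq:X}, there is a finite
family of functions $0\le\Psi\le1$ with the following property. For all large $j$ and all
$x\le x_1$, one of the functions $\Psi(V/\La)$ equals $\mathbf 1_{[0,x]}$ outside an interval of
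length $\eps X$. By \eqref{eq:holder} and Proposition~\ref{prop:upper}, $\gamma_j^2$ is evanescent.

Next, for fixed $\phi\in C_c^\infty(1/2,2)$ and $x\le x_1$, we integrate $\xi'=q\im G$ and use
Lemmas~\ref{lem:smooth} and~\ref{lem:weyl}. This gives
\[
\frac{v^{1/2}}\La\int\phi(\la/\La)\xi(x,\la)\,d\la
=-X^{-1/2}\int_x^{x_1}q\,I\phi(V/\La)+O(\La^{-1/2})=O(\gamma_j+\La^{-1/2}).
\]
The last step is an integration by parts, $V$ being monotone. Expand $\zeta$ in a Fourier series
on $[0,4\La]$. Apply the last bound to finitely many coefficients, and estimate the others by
$\norm\zeta_{1/2}$. We obtain $B_j^{1/2}\le\eps A_j^{1/2}+C_\eps(\gamma_j+\La^{-1/2})$, and thus
\[
X^{-1/2}\int_0^{x_1}|q|B_j^{1/2}\le\eps R_j+C_\eps s_j(\gamma_j+\La^{-1/2}).
\]
As $\eps$ is arbitrary, the left side is evanescent. Lemma~\ref{lem:energy}, again with
arbitrarily small $\eps$, shows that $|Q[a_j](q)|$ is evanescent. By \eqref{eq:compare}, so is
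$|Q[g_j^2](q)|$. For fixed $J$ the form $Q[\chi_J]$ has a square integrable kernel, so
$Q[\chi_J](q)\to0$. Now use \eqref{eq:telescope}.
\end{proof}

\section{The eigenvalues and the norming constants}\label{sec:data}

In this section $x=0$ and $A_j:=A_j(0)$. Let $\mc$ be Lebesgue measure, $\md$ the counting measure
of $\Z$, and $\Pi:=\md-\mc$. Let $I_j:=\{a:\La/2\le\mu(a)\le2\La\}$. For
$\sigma,\sigma'\in\{\mc,\md\}$ define
\begin{gather*}
Y_j^\sigma:=N\La^{-2}\int_{I_j}\delta^2d\sigma,\qquad
S_j^{\sigma\sigma'}:=\iint_{I_j\times I_j}\Phi(D)\,d\sigma\,d\sigma'+Y_j^\sigma+Y_j^{\sigma'},\\
W_j:=\frac1N\sum_{n\in I_j}\Bigl[(D(n,n)-1)^2+\int_{|a-n|\le1/2}(D(a,n)-1)^2da\Bigr],\qquad
\beta_j:=\La^{1/2}\langle\Delta(0,\cdot)^2\rangle .
\end{gather*}
For any such array, $\widetilde S_j$ denotes $\sum_{|l-j|\le C}S_l$, where $C$ may increase from
line to line. From \eqref{eq:index} and $(t-1)^2\lesssim(1+t)\Phi(t)$ we get
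\begin{equation}\label{eq:W}
W_j\lesssim\min\bigl\{X^2,\ \La^{-1/2}(\widetilde S_j^{\mc\md}+\widetilde S_j^{\md\md})\bigr\},\qquad
Y_j^\mc\lesssim\widetilde Y_j^\md+\widetilde W_j,\qquad
Y_j^\md\lesssim\widetilde Y_j^\mc+\widetilde W_j .
\end{equation}

Choose test functions $0\le f,\chi\le1$ as follows. The function $f$ equals $1$ on $[\La/4,4\La]$
and is supported in $[\La/5,5\La]$. The function $\chi$ equals $1$ on $[\La/8,8\La]$ and is
supported in $[\La/9,9\La]$. Put $U(s,t):=\chi(s)\log(|s-t|/\La)$ and
\begin{align*}
U_1(a,b)&:=\bigl(\delta(a)\partial_sU+\delta(b)\partial_tU\bigr)(\mu(a),\mu(b)),\\
\Gamma(a,b)&:=U(\mu(a),\mu(b))-U(\la(a),\la(b))+U_1(a,b),\\
J^{\sigma\sigma'}&:=\iint\Gamma(a,b)f(\mu(b))\,d\sigma(a)\,d\sigma'(b).
\end{align*}
Suppose $f(\mu(b))\ne0$. If $\mu(a)\in[\La/6,6\La]$, then $\Gamma=\Phi(D)$. Otherwise
$\Gamma=O((\delta(a)^2+\delta(b)^2)/\La^2)$ by Taylor's formula, and $\Gamma=0$ unless
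$\mu(a)\asymp\La$. The same bound holds for $\Phi(D)$ when $a$ and $b$ lie in no common $I_l$. Thus
\begin{equation}\label{eq:JS}
|J^{\sigma\sigma'}|\lesssim\widetilde S_j^{\sigma\sigma'},\qquad
S_j^{\sigma\sigma'}\lesssim|J^{\sigma\sigma'}|+\widetilde Y_j^\sigma+\widetilde Y_j^{\sigma'}.
\end{equation}
The next lemma says that sums may be replaced by integrals in $J$, even though $\la(a)$ can be very
irregular.

\begin{lemma}\label{lem:sampling}
For $\sigma\in\{\mc,\md\}$,
\[
|J^{\md\sigma}-J^{\mc\sigma}|\lesssim
\widetilde Y_j^\mc+\widetilde Y_j^\md+\widetilde W_j+\beta_j/v+\La^{-1}.
\]
\end{lemma}
\begin{proof}
We write $\approx$ for equality up to an error of the stated size. Put
$\ell(t):=\log|2\sin t|$ and
\begin{equation}\label{eq:FPsi}
F(s):=\frac1\pi\int_0^sf\dot\theta_0,\qquad
\Psi(s):=\int U(s,t)\,dF(t),\qquad\Omega:=\int\ell(\theta(s))\,dF(s).
\end{equation}
Note that $dF(\mu(b))=f(\mu(b))\,db$. The derivatives of order $l$ of $F$ and $\Psi$ are
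$O(N\La^{-l})$.

We use Poisson summation in the following form. Let $k$ be supported in an interval of length
$O(N)$, with $\partial^lk=O(N^{-l})$ for all $l$. Then $\sum_nk(n+\alpha)-\int k$ is negligible.
Up to a negligible error, uniformly in $a$ and $\alpha$,
\begin{equation}\label{eq:poisson}
\sum_n\frac{k(n+\alpha)}{a-n-\alpha}-\pv\int\frac{k(b)}{a-b}\,db=\pi k(a)\cot\pi(a-\alpha).
\end{equation}

\emph{The logarithmic terms.} The function $\Theta:=(m-i\sqrt z)/(m+i\sqrt z)$ equals
$e^{2i\theta}$ on $(0,\infty)$, and $1-\Theta=-2i\sqrt z\,G$. By Lemma~\ref{lem:weyl},
$(1-\Theta)^{-1}\prec1$, while $\Theta$ and $\log(1-\Theta)$ are $\prec\La^{-1/2}$. The boundary
value of this logarithm is $\ell(\theta)+i(\theta-\pi\lfloor\theta/\pi\rfloor-\pi/2)$. Integration
by parts gives
\[
\pair{U(\la(\cdot),t)}=\frac1\pi\pv\int\partial_sU(s,t)\im\log(1-\Theta(s))\,ds
=\ell(\theta(t))+\rho(t)
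\]
for $t\in[\La/7,7\La]$, where $\partial^l\rho=O(\La^{-l-1/2})$ by Lemma~\ref{lem:smooth}. For
$q=0$ the corresponding remainder is negligible, by Lemma~\ref{lem:weyl}(iii). Since
$\theta(\la(b))=\theta_0(\mu(b))$, the singular terms cancel and
\[
J^{\md\sigma}-J^{\mc\sigma}\approx
\int\bigl[\pair{U_1(\cdot,b)}-\rho(\la(b))\bigr]f(\mu(b))\,d\sigma(b).
\]
Replacing $\rho(\la(b))$ by $\rho(\mu(b))$ costs $O((\widetilde Y_j^\sigma/\La)^{1/2})$. After that,
Poisson summation lets us replace $\sigma$ by $\mc$. Since $\pair{\Psi\circ\mu}$ is negligible,
Taylor's formula gives
\begin{equation}\label{eq:rho}
\int\rho(\la(b))f(\mu(b))\,d\sigma(b)\approx\int\rho\,dF=\pair{\Psi\circ\la}-\Omega
\approx\pair{\delta\,\dot\Psi\circ\mu}-\Omega .
\end{equation}

\emph{The linear terms.} Put $h:=\delta\,\dot F\circ\mu$ and let $0<|\alpha|\le1/2$. Apply
\eqref{eq:poisson} in the variable $b$ to the first term of $U_1$, and in the variable $a$ to the
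second. This is allowed by \eqref{eq:index}. We find, uniformly in $\alpha$,
\begin{multline*}
\sum_{b\in\Z+\alpha}\pair{U_1(\cdot,b)}f(\mu(b))\approx\pair{\delta\,\dot\Psi\circ\mu}\\
+\pi\cot(\pi\alpha)\sum_n\bigl[h(n+\alpha)-h(n)\bigr]-\pv\int\pi h(a)\cot\pi(a-\alpha)\,da .
\end{multline*}
We average this over $\alpha$ if $\sigma=\mc$, and let $\alpha\to0$ if $\sigma=\md$. Together with
\eqref{eq:rho}, this gives
\begin{equation}\label{eq:two}
\begin{aligned}
J^{\md\mc}-J^{\mc\mc}&\approx\Omega+\pv\int\pi h(a)\cot\pi a\,da,\\
J^{\md\md}-J^{\mc\md}&\approx\Omega-\pv\int\pi h(a)\cot\pi a\,da+\sum_n\partial_ah(n).
\end{aligned}
\end{equation}

\emph{Cancellation.} Write $h=F\circ\la-F\circ\mu-R$, where
$R=\delta^2\int_0^1(1-t)\ddot F(\mu+t\delta)\,dt$. For $|a-n|\le1/2$,
\begin{align*}
\Bigl|\frac{R(a)-R(n)}{a-n}\Bigr|
&\lesssim\frac{|\delta(a)|+|\delta(n)|}\La\,|D(a,n)-1|+\frac{\delta(n)^2}{\La^2}\\
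&\lesssim\frac N{\La^2}\bigl(\delta(a)^2+\delta(n)^2\bigr)+\frac{(D(a,n)-1)^2}N .
\end{align*}
So $R$ may be dropped in \eqref{eq:two}. We integrate by parts and use that $\ell$ has mean zero:
\[
\pv\int\pi h\cot\pi a\,da\approx-\int\ell(\pi a)\,d(F\circ\la-F\circ\mu)\approx-\Omega .
\]
This settles the case $\sigma=\mc$. Next, $\partial_a\la(n)=\pi w_n/\sqrt{\la_n}$. The measure with
these masses at the points $\la_n$ is the boundary value of the real part of
$m/(i\sqrt z)=(1+\Theta)/(1-\Theta)$. Hence
\[
J^{\md\md}-J^{\mc\md}\approx2\re\int\Bigl[\log(1-\Theta)+\frac\Theta{1-\Theta}\Bigr]dF .
\]
The bracket is $O(\eta^{-C}|\Theta|^2)$ in $\C_+$, and $\Theta=-G(\Delta+m_0-i\sqrt z)$. By
Lemmas~\ref{lem:smooth} and~\ref{lem:weyl}, the integral is
$O(N\La^{-3/2}\beta_j+\La^{-1})=O(\beta_j/v+\La^{-1})$.
\end{proof}

\begin{lemma}\label{lem:cd}
$S_j^{\mc\mc}\lesssim\widetilde S_j^{\md\md}+\widetilde\beta_j/v+\La^{-1}$ and
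$S_j^{\md\md}\lesssim\widetilde S_j^{\mc\mc}+\widetilde\beta_j/v+\La^{-1}$.
\end{lemma}
\begin{proof}
Put $S^*:=S^{\mc\mc}+S^{\mc\md}+S^{\md\md}$, and note that $S^{\mc\md}=S^{\md\mc}$. Apply
Lemma~\ref{lem:sampling} twice, together with \eqref{eq:W} and \eqref{eq:JS}. For either $\sigma$
this gives
\[
S_j^*\lesssim\widetilde S_j^{\sigma\sigma}+\widetilde W_j+\widetilde\beta_j/v+\La^{-1}.
\]
Insert $W_j\lesssim\La^{-1/2}\widetilde S^*_j$ and iterate. After a fixed number of iterations,
the term that still contains $W$ is $O(\La^{-1})$, because $W_j\lesssim X^2\le\La^C$.
\end{proof}

\begin{lemma}\label{lem:cA}
$vS_j^{\mc\mc}\lesssim\widetilde A_j$ and
$A_j\lesssim v\widetilde S_j^{\mc\mc}+(v\widetilde S_j^{\mc\mc}\widetilde A_j)^{1/2}$.
\end{lemma}
\begin{proof}
Put $Y^*_j:=\La^{-1}\int_{\La/2}^{2\La}\xi^2$. The increasing curve
$\la\mapsto(\theta_0(\la),\theta(\la))$ lies at distance $O(N\La^{-1/2})$ from the diagonal.
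Integrate the distance to the diagonal over the region between them, first vertically and then
horizontally. Since $|\xi(\la(a))|\asymp N|\delta(a)|/\La$, this gives
$Y_j^*\lesssim\widetilde Y_j^\mc$ and $Y_j^\mc\lesssim\widetilde Y_j^*\lesssim\widetilde A_j/v$.

In this proof $\approx$ means equality up to $O(\widetilde Y^\mc_j)$. Put
$P(t):=\int U(\la(a),t)\,da$ and $P_0(t):=\int U(\mu(a),t)\,da$. With the notation \eqref{eq:FPsi},
\[
J^{\mc\mc}=\int\bigl[P_0\circ\mu+\delta\,\dot P_0\circ\mu-P\circ\la\bigr]f\circ\mu\,db
+\int\delta\,\dot\Psi\circ\mu\,da .
\]
By Taylor's formula, the first integral is $\approx-\int(P-P_0)\circ\la\;f\circ\mu\,db$. The second
is $\approx\int(\Psi\circ\la-\Psi\circ\mu)\,da=\int(P-P_0)\,dF$. Therefore
\[
J^{\mc\mc}\approx\int(\dot P-\dot P_0)(t)\,Z(t,\xi(t))\,dt,\qquad
Z(t,r):=F\Bigl(\mu\Bigl(\frac{\theta_0(t)+r}\pi\Bigr)\Bigr)-F(t).
\]
For the relevant values $|r|\lesssim N\La^{-1/2}$, we have $Z=0$ unless $t\in[\La/6,6\La]$. Also
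$|\partial_tZ|\lesssim|r|/\La$ and $0\le\partial_rZ\le1/\pi$, with $\partial_rZ=1/\pi$ for
$t\in[\La/3,3\La]$.

Put $\zeta_1:=\chi\xi$ and $\zeta_2(t):=Z(t,\zeta_1(t))$. Since
$\dot P-\dot P_0=\cH(\chi\dot\xi)$, we get $J^{\mc\mc}\approx\int\zeta_2\,\cH\dot\zeta_1$. Moreover
\[
\zeta_2(s)-\zeta_2(t)=k(s,t)\bigl(\zeta_1(s)-\zeta_1(t)\bigr)
+O\bigl(|\zeta_1(t)|\min\{1,|s-t|/\La\}\bigr),
\]
where $k(s,t)$ is an average of $\partial_rZ(s,\cdot)$. By the Cauchy--Schwarz inequality,
\[
J^{\mc\mc}\approx\frac1{2\pi}\iint k(s,t)\frac{(\zeta_1(s)-\zeta_1(t))^2}{(s-t)^2}\,ds\,dt
+O\bigl(\norm{\zeta_1}_{1/2}(\widetilde Y_j^\mc)^{1/2}\bigr).
\]
The double integral is $\lesssim\norm{\zeta_1}_{1/2}^2\lesssim\widetilde A_j/v$. Its part over
$[\La/3,3\La]^2$, together with $\widetilde Y_j^*$, controls $A_j/v$. Both assertions follow from
\eqref{eq:JS}.
\end{proof}

\begin{theorem}\label{thm:direct}
If $q\in L^2$, then $\cE(q)$ and $\cL(q)$ are finite. If $\cE(q)\to0$ along a bounded sequence in
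$L^2$, then $\norm q_2\to0$.
\end{theorem}
\begin{proof}
By \eqref{eq:Delta} and Hardy's inequality, $\sum\beta_j\lesssim1$. Also
$\sum v_j/\La_j=\sum1/X_j<\infty$. Proposition~\ref{prop:upper} and Lemmas~\ref{lem:cd}
and~\ref{lem:cA} therefore give $\sum v_jS_j^{\md\md}<\infty$. Apart from finitely many terms, this
sum controls $\cL$ and the part of $\cE$ with $1/2\le\mu_k/\mu_n\le2$. Here we use \eqref{eq:u} and
$D(n,n)/D_{nn}=1+O(\delta_n/\mu_n)$. If $\mu_n>2\mu_k$ and $n$ is large, then
$\Phi(D_{kn})\lesssim(\delta_k^2+\delta_n^2)/\mu_n^2$. By \eqref{eq:u} these pairs contribute
$O(\cL)$. This proves the first assertion. We also see that
\begin{equation}\label{eq:ddE}
\sum_jv_jS_j^{\md\md}\lesssim\cE+\cL .
\end{equation}

Next we show that $\cL\lesssim\cE$. Let $L$ be a large integer. Average the inequality
$\delta_k^2\le2(\delta_k-\delta_n)^2+2\delta_n^2$ over $Lk\le n<2Lk$, multiply by $\mu_k^{-1/2}$,
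and sum over $k$. For these pairs $D_{kn}\lesssim1$ by \eqref{eq:minmax}, so
$(\delta_k-\delta_n)^2\lesssim\mu_n^2\Phi(D_{kn})$. Since $n\mu_n^{-1/2}\asymp X(\mu_n)$,
\eqref{eq:X} and \eqref{eq:u} give $\cL\le C_L\cE+CL^{-c}\cL$. The last term can be absorbed.

Let $e_l^2$ be the sum of $u_n\Phi(D_{nn})+\mu_n^{-1/2}\delta_n^2$ over $\mu_n\asymp\La_l$. Since
$|t-1|\lesssim\Phi(t)^{1/2}+\Phi(t)$, the sum of $|w_n-u_n|+u_n|\delta_n|/\mu_n$ over this range is
$O(\La_l^{3/4}e_l+e_l^2)$. It follows that
\begin{equation}\label{eq:ML}
\Delta(0,z)=\sum_n\Bigl[\frac{w_n}{\la_n-z}-\frac{u_n}{\mu_n-z}\Bigr],
\end{equation}
because both sides have the same derivative and vanish at $i\infty$. If $\cE\le1$, then
$\Delta(0,z)\prec\sum_l\La_l^{3/4}e_l/(\La_l+\La_j)$. Schur's test gives $\sum\beta_j\lesssim\cE$.

Now let $\cE(q)\to0$. Then $\cL(q)\to0$, so every weak limit point of the sequence has the
unperturbed data. Thus $q\to0$ weakly. By \eqref{eq:ddE} and Lemma~\ref{lem:cd}, $vS_j^{\mc\mc}$ is
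evanescent. By Lemma~\ref{lem:cA} and Proposition~\ref{prop:upper}, so is $A_j$.
Proposition~\ref{prop:lower} concludes the proof.
\end{proof}

\section{The inverse problem}\label{sec:inverse}

The transformations in the next lemma are classical \cite{PT,GST}. What has to be checked is that
they stay in $L^2$. We call them \emph{elementary moves}.

\begin{lemma}\label{lem:darboux}
Let $q\in L^2$ and $n\ge1$, and put $\la_0:=-\infty$. Each of the following changes turns the data
of $q$ into the data of some $q^*\in L^2$.
\begin{enumerate}
\item Replace $w_n$ by any $w^*>0$.
\item Replace $\la_n$ by any $\la^*\in(\la_{n-1},\la_{n+1})$, and multiply $w_k$ by
$(\la_k-\la_n)/(\la_k-\la^*)$ for every $k\ne n$.
\end{enumerate}
Moreover, $q^*$ depends continuously on $w^*$ or $\la^*$ in the $L^2$ norm.
\end{lemma}
\begin{proof}
Write $\varphi=\varphi_n$ and $m(z)=m(0,z)$. In both cases $q^*=q-2(\log|W|)''$ for a suitable
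function $W$.

(i) Take $W:=1+\gamma\int_x^\infty\varphi^2$ with $1+\gamma=w_n/w^*$. Then $q^*$ lies in $L^2$ and
is continuous in $\gamma$. The new decaying solution is
$\psi-\gamma\varphi W^{-1}\int_x^\infty\varphi\psi$. Its Weyl function is
$m(z)+(w^*-w_n)/(\la_n-z)$, as required.

(ii) The function $t(\la^*):=m(\la^*)-w_n/(\la_n-\la^*)$ is analytic on $(\la_{n-1},\la_{n+1})$.
Let $\vartheta$ be the solution at energy $\la^*$ with $\vartheta(0)=1$ and
$\vartheta'(0)=t(\la^*)$. It is not square integrable. Take $W:=\{\varphi,\vartheta\}$, so that
$W'=(\la_n-\la^*)\varphi\vartheta$.

Apply \eqref{eq:fixed} for large $x$ and bounded $z$, together with its forward version for a
growing solution. Locally uniformly in $\la^*$, we get
\begin{equation}\label{eq:tails}
\frac{\varphi'}\varphi=-\sqrt{V-\la_n}+h_-,\qquad
\frac{\vartheta'}\vartheta=\sqrt{V-\la^*}+h_+,\qquad
|h_\pm|\lesssim\frac1x+e^{-|\cdot|}*|q| .
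\end{equation}
The decaying component of $\vartheta$ changes $h_+$ only by an exponentially small amount. Put
$\Sigma:=\vartheta'/\vartheta-\varphi'/\varphi=W/(\varphi\vartheta)$. For large $x$ we have
$\Sigma\asymp\sqrt V$, so $W$ has no zeros there. Also $W(0)\ne0$, and $W$ is constant if
$\la^*=\la_n$. If $\la^*\ne\la_n$, then at a zero of $W$ either both or neither of
$\varphi,\vartheta$ vanish, so $W$ changes sign. Hence the set of $\la^*$ for which $W$ has no zero
is open and closed, and it is the whole interval.

The two Riccati equations give $\Sigma'=O(\sqrt V(|h_+|+|h_-|))$. Thus
$(\log|W|)''=(\la_n-\la^*)(1/\Sigma)'$ has a locally uniform square integrable majorant. So $q^*$
lies in $L^2$ and is continuous in $\la^*$. Crum's formula gives the new solution
$(\la_n-z)\psi-(\la_n-\la^*)\vartheta\{\varphi,\psi\}/W$, which is $O(|\psi|)$ at infinity. Its Weyl
function is
\[
\frac{(\la_n-z)m(z)-(\la_n-\la^*)t(\la^*)}{\la^*-z},
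\]
and this has the stated poles and residues.
\end{proof}

Given data of finite entropy, put $r_n:=\sum_{k\ne n}u_{\max(k,n)}\Phi(D_{kn})$. This sequence is
summable, so
\begin{equation}\label{eq:rows}
\liminf_{n\to\infty}nr_n=0 .
\end{equation}
By Theorem~\ref{thm:direct}, there is $\eps_0>0$ such that $\norm q_2=1$ implies $\cE(q)>\eps_0$.

\begin{lemma}\label{lem:small}
Any data with $\cE<\eps_0$ are the data of $V+c+q$ for some $c\in\R$ and $\norm q_2\le1$.
\end{lemma}
\begin{proof}
Let $J\to\infty$ through integers with $Jr_J\to0$. Put
$\la_n^J:=\mu_n+\delta_{\min(n,J)}-\delta_J$. This sequence is increasing and equals $\mu_n$ for
$n\ge J$. Its off-diagonal ratios are $D_{kn}$ for $k,n\le J$ and $1$ for $k,n\ge J$. For $k<J<n$
they are
\[
1+t(D_{kJ}-1),\qquad t=\frac{\mu_J-\mu_k}{\mu_n-\mu_k}\le\frac{\mu_J}{\mu_n}.
\]
Since $\Phi(D_{kJ})\le Jr_J/(Ju_J)\to0$, we have $\Phi(1+t(D_{kJ}-1))\lesssim t^2\Phi(D_{kJ})$. By
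\eqref{eq:u}, these pairs contribute $O(Jr_J)$ to the entropy. Put $w_n^J:=w_n$ for $n\le J$ and
$w_n^J:=u_n$ otherwise. For large $J$, the data $\{\la_n^J,w_n^J\}$ have entropy less than
$\eps_0$. By convexity, the same bound holds on the segment that joins them to the unperturbed
data.

At each point $\{\la_n',w_n'\}$ of this segment, replace $w'_n$ for $n>J'$ by
$u_n\prod_{k<J}(\mu_n-\mu_k)/(\mu_n-\la_k')$. The product is $1+O(1/\mu_n)$. By \eqref{eq:u}, the
entropy stays below $\eps_0$ if $J'>J$ is large. The modified path lies in the family of data
obtained from the unperturbed ones by elementary moves of $\la_1,\dots,\la_{J-1}$ and
$w_1,\dots,w_{J'}$. The entropy is continuous in these finitely many parameters. We can therefore
reach the end of the path by a finite chain of small elementary moves along which $\cE<\eps_0$.
Along this chain the potential starts at $0$, is continuous in $L^2$, and never has norm $1$.

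We obtain $q^J$ with $\norm{q^J}_2<1$, $\la_n(q^J)=\la_n-\delta_J$ and $w_n(q^J)=w_n$ for $n\le J$.
Let $q$ be a weak limit point of $q^J$. By weak continuity of the data, $\delta_J$ tends to a limit
$c$ along the same subsequence, and $(c,q)$ is as required.
\end{proof}

\begin{theorem}\label{thm:main}
Let $V$ satisfy \eqref{eq:V}. Data $\{\la_n,w_n\}$ belong to a potential $V+c+q$, with $c\in\R$ and
$q\in L^2$, if and only if $\cE<\infty$. The pair $(c,q)$ is unique, and $c$ is the only constant
for which $\sum(1+|\mu_n|)^{-1/2}(\la_n-\mu_n-c)^2<\infty$.
\end{theorem}
\begin{proof}
First assume \eqref{eq:normal}. The entropy does not change when a constant is added to all the
$\la_n$, and $\sum\mu_n^{-1/2}=\infty$. So everything except sufficiency follows from
Theorem~\ref{thm:direct} and the Borg--Marchenko theorem.

Let $\cE<\infty$. Then $\la_n\gtrsim\mu_n$ for large $n$. Otherwise, by monotonicity, there would be
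arbitrarily large $n$ with $D_{1k}\le1/2$ for $n/2\le k\le n$, and hence
$r_1\gtrsim nu_n\to\infty$. Choose a large $J$ with $Jr_J$ small, using \eqref{eq:rows}, and put
$\hat\la_n:=\mu_n+\delta_{\max(n,J)}$. For $k<J<n$, the ratio $\hat D_{kn}$ lies between $1$ and
$D_{Jn}$. The off-diagonal entropy of $\{\hat\la_n\}$ is therefore at most
$2Jr_J+\sum_{n\ge J}r_n$. Take $J'>J$ and put
\[
\hat w_n:=u_n\quad(n\le J'),\qquad
\hat w_n:=w_n\prod_{k<J}\frac{\la_n-\la_k}{\la_n-\hat\la_k}\quad(n>J').
\]
The product is $1+O(1/\mu_n)$. We use the identity
\begin{equation}\label{eq:product}
\Phi(st)=\Phi(s)+\Phi(t)+(s-1)(t-1).
\end{equation}
It implies $\Phi(st)\lesssim\Phi(s)+\Phi(t)$ for $t$ in a compact subset of $(0,\infty)$. So the
entropy of $\{\hat\la_n,\hat w_n\}$ is as small as we wish if $J$, and then $J'$, are suitably
large. Lemma~\ref{lem:small} realizes these data. Finitely many moves of type (ii) restore
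$\la_1,\dots,\la_{J-1}$, and they also restore $w_n$ for $n>J'$. Moves of type (i) restore the other
norming constants.

Now let $V$ be general. Write $V=V^\flat+q^\flat$, where $V^\flat$ satisfies \eqref{eq:normal} and
$q^\flat\in L^2$ is supported in $[0,R]$. Let $D^\flat_{kn}$ be the ratios of the data of $V$ to
those of $V^\flat$. They have finite entropy by Theorem~\ref{thm:direct}. They are also bounded
above and below. Indeed, the two decaying solutions may be taken equal on $[R,\infty)$, and for
each of them $\psi'^2+\la\psi^2$ varies by a bounded factor on $[0,R]$. So \eqref{eq:thetadot} gives
$\dot\theta\asymp\dot\theta_0$ for large $\la$. By \eqref{eq:product}, data have finite entropy
relative to $V$ exactly when they have finite entropy relative to $V^\flat$.
\end{proof}

Since $c$ depends only on the eigenvalues, we obtain the following.

\begin{corollary}\label{cor:iso}
An increasing sequence is the spectrum of some $H_q+c$ if and only if
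$\sum_{k<n}u_n\Phi(D_{kn})<\infty$. For every $q\in L^2$, the norming constants map the set of
potentials in $L^2$ isospectral to $q$ bijectively onto the set of positive sequences with
$\sum u_n\Phi(w_n/u_n)<\infty$.
\end{corollary}

\section{The Stark operator}\label{sec:stark}

Now $V(x)=x$. Then $\mu_n=-a_n$, $u_n=1$, and $m_0(x,z)=(\ai'/\ai)(x-z)$.

\begin{theorem}\label{thm:stark}
$\norm q_2^2=4\cE(q)$ for every $q\in L^2$. In particular, each isospectral set has exactly one
element of least norm, namely the one with $w_n=1$ for all $n$.
\end{theorem}
\begin{proof}
It is enough to show that $\mathcal D(q):=\norm q_2^2-4\cE(q)$ is invariant under elementary moves.
Indeed, by the proof of Theorem~\ref{thm:main}, finitely many moves take $x+q$ to a potential
within distance $1$ of $V^\flat$ whose entropy relative to $V^\flat$ is arbitrarily small. By
Theorem~\ref{thm:direct}, these potentials differ from $V^\flat$ by functions that tend to $0$ in
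$L^2$. Their entropies relative to $x$ tend to that of $V^\flat$, by \eqref{eq:product} and the
Cauchy--Schwarz inequality. So $\mathcal D$ is constant, and $\mathcal D(0)=0$.

Two moves of the same type and index compose to such a move. Hence we only need to show that the
derivative of $\mathcal D$ vanishes at the starting point of each move. Any two solutions
$f_1,f_2$ at energy $\la_n$ satisfy
\begin{equation}\label{eq:virial}
q\,(f_1f_2)'=f_1f_2+\bigl[f_1'f_2'-(x-\la_n)f_1f_2\bigr]' .
\end{equation}
For a move of type (i), $\partial_\gamma q^*=2(\varphi^2)'$ at $\gamma=0$. Then \eqref{eq:virial}
gives $\partial_\gamma\norm{q^*}_2^2=4(1-w_n)=4\,\partial_\gamma\cE$.

Consider a move of type (ii), at $\la^*=\la_n$. Termwise differentiation gives
$\partial_{\la^*}\cE=t_0+t_1$, where
\[
t_0:=\sum_{k\ne n}\Bigl[\frac{w_k}{\la_k-\la_n}-\frac1{\mu_k-\mu_n}\Bigr],\qquad
t_1:=\sum_{k\ne n}\Bigl[\frac1{\la_k-\la_n}-\frac1{\mu_k-\mu_n}\Bigr].
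\]
This is justified by \eqref{eq:minmax}, $\mu_k\asymp k^{2/3}$ and $\{w_k-1\}\in\ell^2$. Since
$\ai''(a_n)=0$,
\begin{equation}\label{eq:airy}
m_0(0,z)=\frac1{\mu_n-z}+\sum_{k\ne n}\Bigl[\frac1{\mu_k-z}-\frac1{\mu_k-\mu_n}\Bigr].
\end{equation}
Formula \eqref{eq:ML} holds for $V=x$, by subtracting two instances of it for $V^\flat$. It shows
that $\vartheta'(0)=t(\la_n)=t_0$.

By the proof of Lemma~\ref{lem:darboux}, $\partial_{\la^*}q^*=-2Y'$ in $L^2$, where
$Y:=\varphi\vartheta/\varphi'(0)=-1/\Sigma$. From \eqref{eq:virial} and \eqref{eq:tails}, as
$R\to\infty$,
\[
\int_0^RqY'=\int_0^RY+\sqrt R-t_0+o(1).
\]
Normalize $\psi(R,z)=1$ and integrate the identity $\{\dot\psi,\vartheta\}'=\psi\vartheta$. Since
$t_0$ is the regular part of $\psi'(0,z)/\psi(0,z)$ at $\la_n$, we obtain
\[
\int_0^RY=\frac{\ddot\psi}{2\dot\psi}(0,\la_n)-Y(R)\,\dot m(R,\la_n).
\]
The last term tends to $0$. Put $T(x,z):=\sum_k[(\la_{k,x}-z)^{-1}-(\mu_k+x-z)^{-1}]$. By
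\eqref{eq:dubrovin}, $T'=\dot m_0-\dot m$. Also $\dot m_0=-m_0'$, so for nonreal $z$
\[
-\frac{\dot\psi}\psi(0,z)=\int_0^R\dot m\,dx=T(0,z)+m_0(0,z)-T(R,z)-m_0(R,z).
\]
Take regular parts at $\la_n$ and use \eqref{eq:airy}. We have $T(R,\la_n)\to0$ by
\eqref{eq:minmax}, and $m_0(R,\la_n)=-\sqrt R+o(1)$. Hence
$-\ddot\psi/(2\dot\psi)=t_1+\sqrt R+o(1)$. Altogether $\int_0^\infty qY'=-t_0-t_1$, that is,
$\partial_{\la^*}\norm{q^*}_2^2=4\,\partial_{\la^*}\cE$.
\end{proof}

\appendix

\section{The unperturbed equation and a bound on spectral projections}

\begin{proof}[Proof of Lemma~\ref{lem:frame}]
Write $x_\la:=X(\la)$.

(i) The function $|E'|^2+(\la-V)y$ has derivative $-V'y\le0$, so it is at most $2\sqrt\la$. This
gives the last bound. Together with $|E'|^2y\ge1$, it also gives $y\gtrsim\La^{-1/2}$ and
$|m_-|\lesssim\La^{1/2}$. On $[0,x_\la]$ we have $|E'|^2\le2\sqrt\la$, so $E=O(\La^C)$. Beyond
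$x_\la$, comparison gives $|E|\lesssim\La^C\exp((x-x_\la)\sqrt{V(x)-\la})$, and
$x-x_\la\lesssim(V(x)-\la)/v$.

(ii) For $x\ge x_\la$, $\psi_0$ is positive and $\psi_0'/\psi_0\le-\sqrt{V-\la}$. Since
$(E/\psi_0)'=\psi_0^{-2}$ and $G_0=E\psi_0$,
\[
G_0(x)=G_0(x_\la)\frac{\psi_0(x)^2}{\psi_0(x_\la)^2}+\int_{x_\la}^x\frac{\psi_0(x)^2}{\psi_0(t)^2}\,dt,
\qquad\im G_0=\psi_0^2 .
\]
This proves (ii). It also shows that $E(x)\psi_0(t)=O(\La^C)$ for $x\le t$ and $x\lesssim X$. By the
differential equation, the first derivatives of this product obey the same bound. For
$x\le X(K\La)$ and $t\ge X(4K\La)$, these bounds gain a factor $e^{-c\sqrt\La\,t}$.

(iii) Let $\cS$ be the class of functions on $-1\le x\le X(8K\La)$, $\la\asymp\La$, with
$\partial_x^k\partial_\la^lf=O((2+x)^{-k}\La^{-l})$ for all $k,l$. Put $t_s:=sx+(1-s)x_\la$ for
$0\le s\le1$. The substitution $x\mapsto t_s$ preserves $\cS$, uniformly in $s$. By \eqref{eq:V},
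the function
\[
A(x):=\frac{V(x)-\la}{x-x_\la}=\int_0^1V'(t_s)\,ds
\]
belongs to $v\cS$ and satisfies $A\asymp v$. The equation $2(V-\la)h'+V'h=f$ has the solution
\[
h=\cK f:=\frac12\int_0^1\frac{f(t_s)}{\sqrt{sA(x)A(t_s)}}\,ds .
\]
Put $\tau_0:=\cK1\asymp1/v$ and $\tau_{k+1}:=\frac12\cK\tau_k'''$. Since
$\int_0^1(2+t_s)^{-3}s^{-1/2}ds\lesssim1/X$, we have $\tau_k\in v^{-1}\La^{-k}\cS$. Let
$\tilde\tau$ be $\tau_0+\dots+\tau_L$, cut off smoothly between $X(4K\La)$ and $X(8K\La)$. Then
\[
r:=1+\tfrac12\tilde\tau'''-2(V-\la)\tilde\tau'-V'\tilde\tau
\]
is $O(\La^{-L}/v)$ on $[0,X(4K\La)]$ and $O(\La^C)$ everywhere. For $x\le0$ we have
$\tilde\tau'=-1/(2\la)$ and $r=0$.

The function $E_1:=\dot E+\tilde\tau E'-\frac12\tilde\tau'E$ satisfies
\[
-E_1''+(V-\la)E_1=rE,\qquad y\im(E_1/E)=\tau-\tilde\tau .
\]
For $x\le0$, direct computation gives $E_1=i\gamma E$ with a real constant $\gamma$. Since $\im E_1$
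decays at $+\infty$, Green's formula gives $\gamma=\int_0^\infty r\psi_0^2$. Variation of constants
now yields
\[
(\tau-\tilde\tau)(x)=|E(x)|^2\int_x^\infty r\psi_0^2
+\psi_0(x)\int_0^xr(t)\bigl[2\re E(x)\re E(t)\psi_0(t)-\psi_0(x)\re(E(t)^2)\bigr]dt .
\]
Each integrand is $r$ times two of the products bounded in (ii). Hence $\tau-\tilde\tau$ and its
$x$-derivative are $O(\La^{C-L})$, with $C$ independent of $L$.

Finally, let $x=0$. The poles of $m_0$ and of $-1/m_0$ are the points where $\theta_0$ lies in
$\pi\Z$ and in $\pi\Z+\pi/2$, respectively. Since $\dot\theta_0=O(\La^C)$, each $\la$ is at distance
$\gtrsim\La^{-C}$ from all the poles of one of these functions. The Herglotz representation then
bounds every derivative of that function, and so of $\theta_0$, by a power of $\La$. Interpolating
between these bounds and $\tau-\tilde\tau=O(\La^{C-L})$ proves the last assertion.
\end{proof}

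\begin{lemma}\label{lem:density}
Let $U$ be the sum of a nonnegative continuous function and a real function in $L^2(\R)$. Let
$\varrho(x)$ be the diagonal of the kernel of the spectral projection $P$ of $-\partial^2+U$ on
$(-\infty,\la]$. There is an absolute constant $C$ such that, for all $\nu>0$,
\[
\varrho(x)\le\frac C\nu\int e^{-\sqrt\nu|x-t|}\bigl(U(t)-\la-\nu\bigr)_-^2\,dt .
\]
\end{lemma}
\begin{proof}
The function $\varrho$ is bounded. Put $\omega(t):=e^{-\sqrt\nu|x-t|/2}$, $W:=(U-\la-\nu)_-$, and
\[
\cT:=\tr(-\partial^2\omega P\omega)+\nu\int\omega^2\varrho .
\]
A real solution $\varphi$ at energy $\la'\le\la$ satisfies
$\int((\phi\varphi)')^2+(U-\la')\phi^2\varphi^2=\int\phi'^2\varphi^2$ for every compactly supported
Lipschitz $\phi$. Integrate this over the eigenfunction expansion of $P$ and let $\phi\to\omega$.
Since $\omega'^2=\nu\omega^2/4$, we get $\cT\lesssim\int\omega^2W\varrho$.

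The kinetic Lieb--Thirring inequality states that $\tr(-\partial^2\gamma)\gtrsim\int\gamma(t,t)^3dt$
for operators $0\le\gamma\le1$ (see \cite{FLW}). Take a quadratic partition of unity at scale
$\nu^{-1/2}$. On each piece $\omega$ is comparable to a constant, and the total localization error
is $O(\nu\int\omega^2\varrho)$. Applying the inequality on each piece gives
$\int\omega^2\varrho^3\lesssim\cT$. Hence $\nu^{1/2}\int\omega^2\varrho^2\lesssim\cT$, and the
Cauchy--Schwarz inequality yields $\cT\lesssim\nu^{-1/2}\int\omega^2W^2$. Finally,
$\int((\omega\sqrt\varrho)')^2\le\tr(-\partial^2\omega P\omega)$, so Sobolev's inequality gives
$\varrho(x)\lesssim\nu^{-1/2}\cT$.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{CKK} D. Chelkak, P. Kargaev and E. Korotyaev, Inverse problem for harmonic oscillator
perturbed by potential, characterization, \emph{Comm. Math. Phys.} \textbf{249} (2004), 133--196.

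\bibitem{CK} D. Chelkak and E. Korotyaev, The inverse problem for perturbed harmonic oscillator on
the half-line, arXiv:math-ph/0508056. The Dirichlet case appeared in \emph{Ann. Henri Poincar\'e}
\textbf{8} (2007), 1115--1150.

\bibitem{Cl} D. N. Clark, One dimensional perturbations of restricted shifts, \emph{J. Anal. Math.}
\textbf{25} (1972), 169--191.

\bibitem{CLS} A. Comtet, P. Le Doussal and N. R. Smith, The Tracy--Widom distribution at large
Dyson index, arXiv:2510.14433.

\bibitem{DE} I. Dumitriu and A. Edelman, Matrix models for beta ensembles, \emph{J. Math. Phys.}
\textbf{43} (2002), 5830--5847.

\bibitem{FLW} R. L. Frank, A. Laptev and T. Weidl, \emph{Schr\"odinger Operators: Eigenvalues and
Lieb--Thirring Inequalities}, Cambridge University Press, 2022.

\bibitem{GNR} F. Gamboa, J. Nagel and A. Rouault, Sum rules via large deviations,
\emph{J. Funct. Anal.} \textbf{270} (2016), 509--559.

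\bibitem{GS} F. Gesztesy and B. Simon, Uniqueness theorems in inverse spectral theory for
one-dimensional Schr\"odinger operators, \emph{Trans. Amer. Math. Soc.} \textbf{348} (1996),
349--373.

\bibitem{GST} F. Gesztesy, B. Simon and G. Teschl, Spectral deformations of one-dimensional
Schr\"odinger operators, \emph{J. Anal. Math.} \textbf{70} (1996), 267--324.

\bibitem{KS1} R. Killip and B. Simon, Sum rules for Jacobi matrices and their applications to
spectral theory, \emph{Ann. of Math.} \textbf{158} (2003), 253--321.

\bibitem{KS2} R. Killip and B. Simon, Sum rules and spectral measures of Schr\"odinger operators
with $L^2$ potentials, \emph{Ann. of Math.} \textbf{170} (2009), 739--782.

\bibitem{KRS} A. Kiselev, C. Remling and B. Simon, Effective perturbation methods for
one-dimensional Schr\"odinger operators, \emph{J. Differential Equations} \textbf{151} (1999),
290--312.

\bibitem{LK} A. R. Latifova and A. Kh. Khanmamedov, Inverse spectral problem for the
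one-dimensional Stark operator on the half-axis, \emph{Ukra\"in. Mat. Zh.} \textbf{72} (2020),
no.~4.

\bibitem{MT} H. P. McKean and E. Trubowitz, The spectral class of the quantum-mechanical harmonic
oscillator, \emph{Comm. Math. Phys.} \textbf{82} (1982), 471--495.

\bibitem{PT} J. P\"oschel and E. Trubowitz, \emph{Inverse Spectral Theory}, Academic Press, 1987.

\bibitem{RRV} J. Ram\'irez, B. Rider and B. Vir\'ag, Beta ensembles, stochastic Airy spectrum, and a
diffusion, \emph{J. Amer. Math. Soc.} \textbf{24} (2011), 919--944.

\bibitem{Ry} E. Ryckman, A strong Szeg\H o theorem for Jacobi matrices, arXiv:math/0604478.

\bibitem{Si} B. Simon, The sharp form of the strong Szeg\H o theorem, arXiv:math/0402110.

\bibitem{TU} J. H. Toloza and A. Uribe, The Dirichlet problem for perturbed Stark operators in the
half-line, arXiv:2205.09275.

\bibitem{TU2} J. H. Toloza and A. Uribe, Asymptotics of the spectral data of perturbed Stark
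operators in the half-line with mixed boundary conditions, arXiv:2505.15943.

\end{thebibliography}

\end{document}
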